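\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CP}{\mathbb{CP}^{2}}
\newcommand{\CPb}{\overline{\mathbb{CP}}^{2}}
\newcommand{\PP}{\mathbb{CP}^{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fib}{\mathrm{Fib}}

\title[Rational Blowdown Plumbings and Wahl Singularities]{Lengths of Rational Blowdown Plumbings and a Sharp Bound for Wahl Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\ell$ be the length of the rational blowdown plumbing $C_{p,q}$. We prove that if the rational ball $B_{p,q}$ embeds symplectically in a closed symplectic $4$-manifold with $[\omega]=K$, then $\ell\le 6K^2+2$. This bounds the Wahl singularities in stable degenerations of all surfaces of general type, including the previously open case $p_g=0$. Equality is attained for $K^2=1,2,3,4$. We also show that any minimal exotic $\CP\#k\CPb$, $k\le 8$, obtained from a rational surface by symplectic rational blowdown can be obtained using plumbings of length at most $56-6k$, and that the exotic $\CP\#7\CPb$ of Akhmedov and Sakall{\i} can be realized as a complex surface.
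\end{abstract}

\subjclass{Primary 57R17; Secondary 14J29, 14J17, 57R55}
\keywords{symplectic 4-manifold, rational blowdown, Wahl singularity, stable surface}

\maketitle

\section{Introduction}

The rational blowdown of Fintushel and Stern \cite{FS}, generalized by J. Park \cite{P1}, has been a principal source of small exotic $4$-manifolds for two decades. Park \cite{P2} applied it to a rational surface and found an exotic $\CP\#7\CPb$, and Stipsicz and Szab\'o \cite{SS} then found an exotic $\CP\#6\CPb$. Lee and Park \cite{LP} carried the method into algebraic geometry, where it becomes the smoothing of Wahl singularities. Akhmedov and Sakall{\i} \cite{AS} replaced the elliptic fibrations of these constructions by genus two fibrations, which gave them plumbings of lengths $10$ and $12$, and they asked whether some of their manifolds are complex surfaces. Each of these works searches for long plumbings in a rational surface. It is natural to ask how long such plumbings can be.

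The algebraic form of this question is the effective boundedness problem for stable surfaces \cite{KSB}. By Alexeev's theorem \cite{Al}, only finitely many Wahl singularities occur for a given $K^2$, but the theorem does not say which. Lee \cite{Lee} obtained an explicit bound when the resolution is of general type. Rana and Urz\'ua \cite{RU} proved the optimal bound $\ell\le4K^2+1$ for non-rational surfaces with one singular point, and with Figueroa \cite{FRU} they treated non-rational surfaces with several. Evans and Smith \cite{ES}, building on Khodorovskiy \cite{Kh}, proved $\ell\le 4K^2+7$ for symplectic embeddings of $B_{p,q}$ when $[\omega]=K$ and $b_2^+>1$. All of these arguments use the positivity of the canonical class of a minimal model of the resolution. They give no bound in terms of $K^2$ when the resolution is rational, which is the case in all the constructions above.

In this paper we settle that case. We prove $\ell\le6K^2+2$ for every closed symplectic $4$-manifold with $[\omega]=K$ (Theorem~\ref{main}), and hence for all stable degenerations (Corollary~\ref{stable}). The bound is attained by complex surfaces with $p_g=0$ and $K^2=1,2,3,4$ (Theorem~\ref{sharp}). In particular the inequality of Evans and Smith is false for $b_2^+=1$. For $b_2^+>1$ we improve it to $\ell\le 4K^2+1$. For the plumbings $C_p$ of Fintushel and Stern we obtain $p\le4K^2+3$. The plumbing $C_{11}$ of \cite{AS} attains this value, and we show that its rational blowdown is a complex surface of general type (Theorem~\ref{genus2}). Some condition on $\omega$ is needed in such bounds, by examples of Evans and Urz\'ua \cite{EU}. We show, however, that no condition is needed if one only cares about the smooth manifold produced (Theorem~\ref{all}).

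Let us outline the argument. Remove the string of $(-2)$-spheres from one end of the plumbing, and let $D$ be the sum of the remaining spheres. Even when no multiple of $K$ is represented by pseudoholomorphic curves, the class $2K+D$ is. We determine its Zariski decomposition, which is governed by a single exceptional sphere. The positive part has non-negative square, and this bounds the length of $D$. The only way the removed string can still be long is for the exceptional sphere to close it into a cycle $R$. In that case we pair the positive part with $K+R$. The class $2K+D$ is a classical tool for curves on rational surfaces, used by Kumar and Murthy \cite{KuM} and by Palka \cite{Pa}. The cycles $R$ appear among the long diagrams of \cite{RU}, and the symplectic setting is that of \cite{ES}.

\section{Preliminaries and background}

We collect here the facts about plumbings and pseudoholomorphic curves that we use. Classes are taken in real cohomology, and surfaces are identified with their Poincar\'e duals.

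\subsection{Rational blowdown and rational blowup}\label{rb}
Let $0<q<p$ be coprime, and write $p^2/(pq-1)=[b_1,\dots,b_\ell]$ with all $b_i\ge2$. The plumbing $C_{p,q}$ is a chain of spheres $C_1,\dots,C_\ell$ with $C_i^2=-b_i$, and $\ell$ is its \emph{length}. It resolves the Wahl singularity $\frac1{p^2}(1,pq-1)$, whose $\Q$-Gorenstein Milnor fiber is the rational ball $B_{p,q}$. Reversing the chain replaces $q$ by $p-q$. All these chains arise from $[4]$ by the two operations
\[
[b_1,\dots,b_\ell]\mapsto[2,b_1,\dots,b_\ell+1],\qquad [b_1,\dots,b_\ell]\mapsto[b_1+1,\dots,b_\ell,2],
\]
which send $(p,q)$ to $(2p-q,p)$ and $(p+q,q)$ respectively \cite{KSB}. By induction
\begin{equation}\label{sum}
\sum_i(b_i-2)=\ell+1,\qquad p\le \Fib_{\ell+2},
\end{equation}
where $\Fib_1=\Fib_2=1,\ \Fib_3=2,\dots$ are the Fibonacci numbers. If $\ell\ge2$ we orient the chain so that $b_1=\dots=b_t=2$ and $b_{t+1}\ge3$ for some $t\ge1$. Then either $\ell=t+1$ and $b_\ell=t+4$, which is the plumbing of Fintushel and Stern with $p=\ell+1$, or $\ell\ge t+2$ and $b_\ell=t+2$. We put
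\[
T=C_1+\dots+C_t,\qquad D=C_{t+1}+\dots+C_\ell,\qquad C=T+D.
\]

Suppose that the chain is symplectically embedded in a closed symplectic $4$-manifold $X$ with canonical class $K$. We may take the intersections to be orthogonal. The rational blowdown $Y$ replaces a neighborhood of the chain by $B_{p,q}$, and it is symplectic \cite{Sym}. Conversely, a symplectic embedding of $B_{p,q}$ in $Y$, of any size, can be rationally blown up to give such an $X$ \cite{Kh,ES}. There is an orthogonal splitting $H^2(X;\R)=H^2(Y;\R)\oplus\langle C_1,\dots,C_\ell\rangle$, in which
\begin{equation}\label{classes}
H:=K_Y=K+\Delta,\qquad \Delta=\sum d_iC_i,\qquad [\omega_Y]=[\omega_X]+\sum a_iC_i.
\end{equation}
Let $M$ be the intersection matrix of the chain. All entries of $-M^{-1}$ are positive, so $a_i>0$. Its entries in positions $(1,1)$, $(1,\ell)$, $(\ell,\ell)$ are
\begin{equation}\label{corners}
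(pq-1)/p^2,\qquad 1/p^2,\qquad (p(p-q)-1)/p^2.
\end{equation}
We also have the standard formulas
\begin{equation}\label{disc}
0<d_i<1,\qquad d_1=1-q/p,\qquad d_\ell=q/p,\qquad H^2=K^2+\ell.
\end{equation}

\subsection{Pseudoholomorphic curves}\label{curves}
Fix a compatible almost complex structure $J$ on $X$ for which the $C_i$ are holomorphic. A \emph{curve} means the image of a closed connected simple $J$-holomorphic curve. A class is \emph{effective} if it is a possibly empty sum of curves, and \emph{nef} if it pairs non-negatively with every curve. Positivity of intersections has two consequences that we use constantly. A sum of curves is nef as soon as it pairs non-negatively with its own components. If $A$ is effective and $A\cdot\Gamma<0$ for a curve $\Gamma$, then $A-\Gamma$ is effective.

We always take $J$ generic away from the chain. A curve $\Gamma$ of genus $g$ other than the $C_i$ then has non-negative index, that is, $K\cdot\Gamma\le g-1$. The adjunction inequality gives $\Gamma^2\ge g-1$. So $\Gamma$ is either nef, or an embedded sphere with $\Gamma^2=K\cdot\Gamma=-1$, which we call an \emph{exceptional curve}.

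The following statements come from the theorem of Taubes and the wall crossing formula. They hold for every compatible $J$.

\begin{theorem}[\cite{T,LL1,Liu,LL2}]\label{SW}
Let $X$ be a closed symplectic $4$-manifold.
\begin{enumerate}
\item[(a)] If $X$ is rational and $A$ is an integral class with $A^2\ge K\cdot A$, then $A$ or $K-A$ is effective.
\item[(b)] If $X$ is neither rational nor ruled, then $2K$ is effective. In particular $K\cdot[\omega]\ge0$.
\item[(c)] The class of any symplectic $(-1)$-sphere is effective.
\end{enumerate}
\end{theorem}

Here blowups of rational and ruled manifolds count as rational and ruled. In Subsection~\ref{arbitrary} we also need relative inflation.

\begin{theorem}[\cite{MO}]\label{inflation}
Let $(X,\omega)$ be rational, and let $S$ be a union of symplectic spheres meeting orthogonally. Let $A$ be a rational class with $A^2>0$ and $A\cdot[\omega]>0$, pairing non-negatively with the components of $S$ and with all symplectic $(-1)$-spheres. Then there is a path of symplectic forms $\omega_s$, $s\ge0$, with $\omega_0=\omega$ and $[\omega_s]=[\omega]+sA$, for which the components of $S$ stay symplectic.
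\end{theorem}

\section{Wahl singularities in degenerations of surfaces}

A \emph{stable surface} is a projective surface with semi log canonical singularities and ample canonical class. The \emph{T-singularities} are the rational double points and the quotients $\frac{1}{np^2}(1,npq-1)$, and the latter have index $p$. They are exactly the quotient singularities with a $\Q$-Gorenstein smoothing \cite{KSB}.

\subsection{From stable surfaces to rational balls}
The next lemma is well known (compare \cite{ES}). We include the argument to cover both of its cases.

\begin{lemma}\label{ball}
Let $W$ be a stable surface with a point $w$ of type $\frac1{np^2}(1,npq-1)$, $p\ge2$. Assume that $W$ has a $\Q$-Gorenstein smoothing, or that $W$ has only T-singularities. Then $B_{p,q}$ embeds symplectically in a closed symplectic $4$-manifold $Y$ with $[\omega]=K_Y$ and $K_Y^2=K_W^2$. In the first case $Y$ is the smooth fiber.
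\end{lemma}

\begin{proof}
Near $w$, the fibers of a smoothing are $\{xy=h_s(z^p)\}/\mu_p$. Here $\mu_p$ acts with weights $(1,-1,q)$, $h_0(u)=u^n$, and the polynomial $h_s$ has distinct nonzero roots for $s\ne0$. A pluricanonical embedding of the family gives a form that is K\"ahler on each fiber and represents its canonical class. We make this form a multiple of the Euclidean form near $w$, without changing its class. To do so, add a small cut-off logarithmic pole to a local potential, and take the regularized maximum with a Euclidean potential.

Let $z_0$ be a root of $h_s(z^p)$ of least modulus. The image of $\{|x|=|y|,\ z\in[0,z_0]\}$ is the standard Lagrangian $(p,q)$-pinwheel, and it has a neighborhood symplectomorphic to a copy of $B_{p,q}$ \cite{LM,ES}.

In the second case, make the form Euclidean near every singular point of $W$. Replace each local equation $f=0$ by $f=\epsilon\rho$, where $\rho$ is a radial cut-off function. For small $\epsilon$ this gives a symplectic manifold $Y$, containing $B_{p,q}$ as before. The classes $[\omega]$ and $K_Y$ agree with $K_W$ outside the Milnor fibers and vanish on them. Since the links are rational homology spheres, $[\omega]=K_Y$ and $K_Y^2=K_W^2$.
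\end{proof}

\subsection{Plumbings that meet a ruling in four points}
In this subsection $X$ is a smooth complex projective surface with a fibration over $\PP$ whose general fiber $F$ is a rational curve.

\begin{lemma}\label{vanish}
Let $Z\subset X$ be a normal crossing curve that meets the general fiber in four points with non-constant cross-ratio. Then $H^2(X,T_X(-\log Z))=0$.
\end{lemma}

\begin{proof}
By Serre duality it suffices to show that $\Omega^1_X(\log Z)\otimes K$ has no nonzero section on a general $F$. Its restriction to $F$ is an extension of $\Omega^1_F(Z\cap F)\otimes K|_F=\mathcal O$ by $\mathcal O(-2)$. The extension class is the Kodaira--Spencer class of the family of $4$-pointed lines, which is nonzero. So the restriction is $\mathcal O(-1)^{\oplus2}$.
\end{proof}

\begin{lemma}\label{smooth}
Let $C=T+D\subset X$ be a holomorphic chain $C_{p,q}$ satisfying the hypothesis of Lemma~\ref{vanish}. Assume that $H^2=\kappa>0$, and that $d_i>1/2$ for $i>t$. Assume also that $2K+D=\kappa F+N$, where $N$ is an effective divisor supported on $T\cup E$ for some curve $E$ with $H\cdot E>0$.

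Then the rational blowdown of $X$ is diffeomorphic to a surface with ample canonical class, $p_g=0$ and $K^2=\kappa$, which has a normal stable degeneration with a point $\frac1{p^2}(1,pq-1)$.
\end{lemma}

\begin{proof}
We have $2H=\kappa F+N+(2\Delta-D)$, and every $C_i$ has positive coefficient in $2\Delta-D$. As $H\cdot C_i=0$ and $H\cdot E>0$, the class $H$ is nef. A curve outside the chain with $H\cdot\Gamma=0$ lies in a fiber and is disjoint from the chain. It has $K\cdot\Gamma=0$, so it is a $(-2)$-curve. Contracting these curves and the chain gives a surface $W$ with ample canonical class, whose singularities are the Wahl point and rational double points.

Let $Z$ be the contracted locus. By \cite[Theorem 2]{LP}, $H^2(W,T_W)=H^2(X,T_X(-\log Z))$, and this vanishes by Lemma~\ref{vanish}. Hence the local $\Q$-Gorenstein smoothings extend to a smoothing of $W$. Its general fiber has the stated invariants. It is diffeomorphic to the rational blowdown, because the Milnor fiber of a rational double point is diffeomorphic to its resolution.
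\end{proof}

\section{The bicanonical class of a plumbing}\label{bican}

Throughout this section $X$ is a closed symplectic $4$-manifold containing a symplectic chain $C_{p,q}$ with $\ell\ge2$, and $J$ is as in Subsection~\ref{curves}. We assume:
\begin{enumerate}
\item[$(*)$] $H$ is nef and $\kappa:=H^2>0$. If $b_2^+(X)>1$, then $H\cdot\Gamma>0$ for every curve $\Gamma$ outside the chain.
\end{enumerate}
An exceptional curve has $H\cdot\Gamma=-1+\sum d_i\,C_i\cdot\Gamma$. Since $d_i<1$, it follows that
\begin{equation}\label{two}
C\cdot\Gamma\ge2\quad\text{for every exceptional curve }\Gamma.
\end{equation}

Put $L=2K+D$. By \eqref{sum} and adjunction, $K\cdot D=\ell+1$ and $D^2=-\ell-3$. With $K^2=\kappa-\ell$ this gives
\begin{equation}\label{Lsquare}
L^2=4\kappa+1-\ell,\qquad K\cdot L=2\kappa+1-\ell.
\end{equation}
Let $v_i$ be the number of neighbors of $C_i$ in $D$. Then
\begin{equation}\label{LC}
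L\cdot C_i=0\ \ (i<t),\qquad L\cdot C_t=1,\qquad L\cdot C_i=b_i-4+v_i\ge0\ \ (i>t).
\end{equation}
The last inequality holds because both ends of $D$ have $b_i\ge3$, and $b_\ell\ge5$ when $D$ is a single sphere.

\begin{lemma}\label{eff}
Either $X$ is rational or $2K$ is effective. In both cases $L$ is effective.
\end{lemma}

\begin{proof}
Suppose that $X$ is ruled over a surface of positive genus. The fiber class is orthogonal to every sphere, so it is a nonzero class of square zero in $H^2(Y;\R)$. Hence $b_2^-(Y)\ge1$, and $\kappa=9-4b_1(Y)-b_2^-(Y)\le0$, contrary to $(*)$. The first claim now follows from Theorem~\ref{SW}(b).

If $2K$ is effective, so is $L$. If $X$ is rational, note that $L^2-K\cdot L=2\kappa>0$. The class $K-L$ is not effective, since $H\cdot(K-L)=-\kappa<0$. So $L$ is effective by Theorem~\ref{SW}(a).
\end{proof}

Thus $L$ can be negative only on exceptional curves. We now find their positions.

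\begin{lemma}\label{position}
Let $E$ be an exceptional curve with $L\cdot E<0$. Then $E\cdot T=E\cdot D=1$, and the component of $T$ that $E$ meets is $C_1$ or $C_t$. Moreover, $E$ does not meet both $C_1$ and $C_\ell$.
\end{lemma}

\begin{proof}
Since $L\cdot E=D\cdot E-2$, we have $D\cdot E\le1$.

Suppose $T\cdot E\ge2$. Let $C_i$ and $C_{i'}$ be the first and last components of $T$ that meet $E$. The class $G=E+C_i+\dots+C_{i'}$ is nef, and $G\cdot E\ge1$. As $L-E$ is effective, $L\cdot G\ge1$. But \eqref{LC} gives $L\cdot G\le L\cdot E+1\le0$. This contradiction and \eqref{two} show that $T\cdot E=D\cdot E=1$, and so $L\cdot E=-1$.

Suppose $E$ meets $C_i$ with $1<i<t$. Then $G=2E+2C_i+C_{i-1}+C_{i+1}$ is orthogonal to its components, hence nef. But $L\cdot G\le-2+1<0$, which is impossible.

Finally, suppose $E$ meets $C_1$ and $C_\ell$. Then $H\cdot E=0$ by \eqref{disc}, so $b_2^+=1$. Let $E'$ be the projection of $E$ to $H^2(Y;\R)$. It is $E$ plus a positive combination of the $C_i$, so it has positive area. By \eqref{corners},
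\[
E'^2=-1+\frac{(pq-1)+2+(p(p-q)-1)}{p^2}=0.
\]
This is impossible, because $E'$ lies in the negative definite space $H^\perp$.
\end{proof}

If there is no such $E$, then $L$ is nef, and we put $P=L$ and $r=0$. Otherwise fix one, and let $C_j$ be the component of $D$ that it meets. Put $T_0=E$, and list the components of $T$ as $T_1,\dots,T_t$, starting from the end that meets $E$. The classes
\[
e_a=T_0+T_1+\dots+T_a\qquad(0\le a\le t)
\]
are pairwise orthogonal, with $e_a^2=K\cdot e_a=-1$. Define $r$ by $T_r=C_t$. Thus $r=t$ if $E$ meets $C_1$, and $r=1$ if $E$ meets $C_t$. By \eqref{LC}, $L\cdot e_a=-1$ for $a<r$ and $L\cdot e_a=0$ for $a\ge r$. Therefore
\[
P=L-e_0-\dots-e_{r-1}
\]
is orthogonal to every $e_a$, and so to every $T_a$. In all cases \eqref{Lsquare} gives
\begin{equation}\label{Psquare}
P^2=4\kappa+1-\ell+r,\qquad K\cdot P=2\kappa+1-\ell+r.
\end{equation}

\begin{lemma}\label{nef}
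The class $P$ is effective and nef.
\end{lemma}

\begin{proof}
We may assume $r\ge1$. Suppose that $L_a=L-e_0-\dots-e_{a-1}$ is effective, with $a<r$. We have $L_a\cdot T_a=-1$, and $L_a\cdot T_b=0$ for $b<a$. So we can subtract $T_a,T_{a-1},\dots,T_0$ in this order, since each has product $-1$ with what remains. Hence $L_{a+1}$ is effective, and by induction so is $P$.

It remains to check $P$ on the exceptional curves other than $E$, and on the components of $D$.

Let $\Gamma\neq E$ be exceptional. If $\Gamma$ misses all the $T_a$, then $P\cdot\Gamma=C\cdot\Gamma-2\ge0$ by \eqref{two}. Otherwise let $T_a$ be the first one that it meets. The class $\Gamma+e_a$ has product $\Gamma\cdot T_a-1\ge0$ with both $\Gamma$ and $T_a$, and product $0$ with $T_b$ for $b<a$. So it is nef, and $P\cdot\Gamma=P\cdot(\Gamma+e_a)\ge0$.

For $i>t$ and $i\ne j$ we have $P\cdot C_i=L\cdot C_i\ge0$. For the remaining sphere,
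\[
P\cdot C_j=b_j-4+v_j-r.
\]
Put $m_a=C_j\cdot e_a\ge1$. The effective class $G=C_j+\sum m_ae_a$ is orthogonal to all $T_a$, and $G\cdot C_j=\sum m_a^2-b_j$. If this number is non-negative, then $G$ is nef and $P\cdot C_j=P\cdot G\ge0$. Otherwise $b_j>\sum m_a^2$, and there are three possibilities.
\begin{enumerate}
\item[(i)] If $j=t+1$, then $m_t=2$, so $b_j\ge t+5$ and $P\cdot C_j>0$.
\item[(ii)] If $t+1<j<\ell$, then $b_j\ge t+2$ and $v_j=2$, so $P\cdot C_j\ge t-r\ge0$.
\item[(iii)] If $t+1<j=\ell$, then $E$ misses $C_1$ by Lemma~\ref{position}. So $t\ge2$ and $r=1$, and $P\cdot C_j=t-2\ge0$.\qedhere
\end{enumerate}
\end{proof}

\begin{prop}\label{key}
Under $(*)$, at least one of the following holds:
\begin{enumerate}
\item[(a)] $\ell\le4\kappa+2$;
\item[(b)] $t+2\le\ell\le4\kappa+1+t$ and $t\le2\kappa+1$.
\end{enumerate}
In particular $\ell\le6\kappa+2$. If $X$ is not rational, then $\ell\le4\kappa+1$.
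\end{prop}

\begin{proof}
By Lemma~\ref{nef}, $P^2\ge0$, so $\ell\le4\kappa+1+r$. If $X$ is not rational, then also $K\cdot P\ge0$, so $\ell\le2\kappa+1+r$. Since $\kappa\ge1$, this proves everything when $r\le1$.

Suppose $r\ge2$. Then $r=t$, the curve $E$ meets $C_1$, and $j<\ell$. So $\ell\ge t+2$ and $b_\ell=t+2$. The class
\[
R=E+C_1+\dots+C_j
\]
is a cycle of spheres, so $R\cdot(K+R)=0$. If $X$ is rational, then $K+R$ is effective by Theorem~\ref{SW}(a), because $-R$ has negative area. If not, then $2(K+R)$ is effective. In either case $P\cdot(K+R)\ge0$.

For $t<i\le j$ we have $P\cdot C_i=b_i-2-\delta_{i,t+1}-t\,\delta_{i,j}$. Hence
\[
P\cdot R=\sum_{i\le j}(b_i-2)-1-t.
\]
Adding $K\cdot P$ from \eqref{Psquare} and using \eqref{sum}, we obtain
\begin{equation}\label{cycle}
0\le P\cdot(K+R)=2\kappa+1-\sum_{i>j}(b_i-2)\le 2\kappa+1-t.
\end{equation}
This proves (b).

Finally, let $X$ be non-rational. The effective class $A=R+e_0+\dots+e_t$ satisfies
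\[
A\cdot T_a=0,\qquad A\cdot C_i=\delta_{i,j}-P\cdot C_i\ \ (t<i\le j),\qquad K\cdot A=P\cdot R-1.
\]
If $P\cdot R=0$, then $P$ vanishes on each component of $R$. So $A$ is nef with $K\cdot A=-1$, which is impossible as $2K$ is effective. Hence $P\cdot R\ge1$. Now \eqref{cycle} gives $t\le2\kappa$, and so $\ell\le2\kappa+1+t\le4\kappa+1$.
\end{proof}

\section{The Main Theorems}

We first prove the bound, then construct the extremal examples, and finally treat rational blowdowns with arbitrary symplectic forms.

\subsection{The bound on the length}

\begin{theorem}\label{main}
Let $(Y,\omega)$ be a closed symplectic $4$-manifold with $[\omega]=K_Y$. Suppose that $B_{p,q}$ embeds symplectically in $Y$, and let $\ell$ be the length of $C_{p,q}$. Then
\[
\ell\le6K_Y^2+2\qquad\text{and}\qquad p\le(2K_Y^2+2)\,\Fib_{4K_Y^2+3}.
\]
If $b_2^+(Y)>1$, then $\ell\le4K_Y^2+1$. If $q=1$, then $p\le4K_Y^2+3$.
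\end{theorem}

\begin{proof}
We have $\kappa=K_Y^2=[\omega]^2\ge1$, so we may assume $\ell\ge2$. Let $X$ be the rational blowup. By \eqref{classes}, a curve $\Gamma$ outside the chain satisfies
\[
H\cdot\Gamma=[\omega_X]\cdot\Gamma+\sum a_i\,C_i\cdot\Gamma>0.
\]
Thus $(*)$ holds, and Proposition~\ref{key} gives both bounds on $\ell$. If $q=1$, then $\ell=t+1$, so we are in case (a) and $p=\ell+1\le4\kappa+3$.

It remains to bound $p$ in general. In case (a), $p\le\Fib_{4\kappa+4}\le2\,\Fib_{4\kappa+3}$. In case (b), the chain comes from a chain $C_{p',q'}$ of length $\ell-t\le4\kappa+1$ by applying the first operation of Subsection~\ref{rb} $t$ times. So $p=p'+t(p'-q')\le(2\kappa+2)\Fib_{4\kappa+3}$.
\end{proof}

\begin{cor}\label{stable}
Let $W$ be a stable surface that has a $\Q$-Gorenstein smoothing, or that has only T-singularities. For every point $\frac1{np^2}(1,npq-1)$ of $W$, the length of $C_{p,q}$ is at most $6K_W^2+2$. Every normal point of $W$ has index at most $(2K_W^2+2)\,\Fib_{4K_W^2+3}$.
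\end{cor}

\begin{proof}
For T-singularities, combine Lemma~\ref{ball} with Theorem~\ref{main}. Every other normal singular point of $W$ is strictly log canonical, and so has index at most $6$ \cite{KSB}.
\end{proof}

\subsection{Plumbings of length $6K^2+2$}

\begin{theorem}\label{sharp}
For $\kappa=1,2,3,4$ there is a smooth complex surface with ample canonical class, $p_g=0$ and $K^2=\kappa$ that has a normal stable degeneration containing the Wahl singularity
\[
[\underbrace{2,\dots,2}_{2\kappa+1},\,4\kappa+4,\,\underbrace{2,\dots,2}_{4\kappa-1},\,2\kappa+3]
\]
of length $6\kappa+2$. Hence the bound $6K^2+2$ is attained in Theorem~\ref{main} and in Corollary~\ref{stable}.
\end{theorem}

\begin{proof}
Put $t=2\kappa+1$ and $m=2\kappa-1$. The chain arises from $C_{4\kappa+2,1}$ by applying the first operation $t$ times. So $p=(2\kappa+1)(4\kappa+3)$ and $p-q=4\kappa+1$. The $d_i$ vary linearly along strings of $(-2)$-spheres, with $d_i=id_1$ for $i\le t+1$. Thus
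\begin{equation}\label{exdisc}
d_1=\frac{4\kappa+1}{p},\qquad d_{t+1}=1-\frac1p,\qquad d_\ell=1-\frac{4\kappa+1}p,
\end{equation}
and $d_i>1/2$ for $i>t$.

We first construct a rational function. In the symmetric group on $\kappa+3$ letters, consider the transpositions $(i,i+1)$ with $1\le i\le\kappa+1$. Let $\sigma_\infty$ be the product of those with $i$ odd, and $\sigma_0$ the product of those with $i$ even. Then $\sigma_\infty\sigma_0\cdot(\kappa+2,\kappa+3)$ is a $(\kappa+3)$-cycle. Multiplying by $4-\kappa$ further transpositions turns it into an $m$-cycle, which we call $\sigma_1^{-1}$.

By the Riemann existence theorem there is a connected cover $\phi$ of $\PP$ with monodromies $\sigma_\infty,\sigma_0,\sigma_1$ over $\infty,0,1$, and with $5-\kappa$ other simple branch points. The total ramification is $(\kappa+1)+(2\kappa-2)+(5-\kappa)=2(\kappa+3)-2$, so $\phi$ is a rational function $\phi(x)$. Among its zeros and poles, $\kappa+1$ are double and four are simple. It has a double pole, and it has two simple zeros since $\sigma_0$ fixes $1$ and $\kappa+3$.

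Let $a(x)$ be a function of degree $2$ with a double zero at that pole and with poles at those two zeros, and put $b=a\phi$. Then $b$ has degree $\kappa+1$, and its divisor is disjoint from that of $a$. In $\PP\times\PP$, fibered by $x$, consider
\[
A=\{y^2=a(x)\},\qquad B=\{y^2=b(x)\}.
\]
Each of $a,b$ has exactly two simple zeros or poles. So $A$ and $B$ are irreducible rational curves, with one node and $\kappa$ nodes respectively. We have $A^2=8$, $B^2=4\kappa+4$ and $A\cdot B=2\kappa+6$. The two curves meet only over $\phi^{-1}(1)$. They have contact of order $m$ at two points $z_\pm$ of one fiber $F_0$, to which both are transverse, and they cross at $8-2\kappa$ other points. We now blow up as follows.
\begin{enumerate}
\item Separate $A$ and $B$ by $2\kappa+6$ blowups. Over $z_\pm$ this creates a chain $G^\pm_1,\dots,G^\pm_m$, with $G_1^\pm$ meeting $F_0$ and $G_m^\pm$ meeting $A$ and $B$.
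\item Blow up $B\cap G_m^+$, $A\cap G_m^-$, and the $\kappa$ nodes of $B$.
\item Blow up the node of $A$, and call the exceptional curve $C_t$.
\item Blow up $t$ more times along one branch of $A$ at this node, each time on the newest exceptional curve. Call the new curves $C_{t-1},\dots,C_1,E$.
\end{enumerate}
In the resulting surface $X$ the proper transforms satisfy
\begin{align*}
A^2&=8-(2\kappa+6)-1-4-t=-(4\kappa+4),\\
B^2&=4\kappa+4-(2\kappa+6)-1-4\kappa=-(2\kappa+3),
\end{align*}
while $F_0$, the $G^\pm_i$ and $C_1,\dots,C_t$ have square $-2$. So
\[
C_1,\dots,C_t,\ A,\ G_m^+,\dots,G_1^+,\ F_0,\ G_1^-,\dots,G_m^-,\ B
\]
is the required chain. We made $5\kappa+10$ blowups, so $H^2=8-(5\kappa+10)+(6\kappa+2)=\kappa$.

On $\PP\times\PP$ we have $2K+A+B+F_0=\kappa F$. Each blowup in steps (1)--(3) is of one of two kinds. Either its center is a triple point of the current divisor and the new curve belongs to $D$, or its center is a double point and the new curve does not belong to $D$. Both kinds preserve the relation. The centers in step (4) are simple points. Therefore $2K+D=\kappa F+N$, with $N$ effective and supported on $T\cup E$.

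By \eqref{exdisc}, $H\cdot E=d_1+d_{t+1}-1=4\kappa/p>0$. The chain meets a general fiber in the points $\pm\sqrt a,\pm\sqrt b$, whose cross-ratio varies because $\phi$ does. Lemma~\ref{smooth} now gives the surface, and Lemma~\ref{ball} gives the embedding of $B_{p,q}$.
\end{proof}

\subsection{The plumbing from the genus two fibration VIII-1, VIII-4}
Akhmedov and Sakall{\i} \cite[Section 5, Case 1]{AS} start with the genus two fibration on $\CP\#13\CPb$ with singular fibers VIII-1 and VIII-4. They deform the first fiber into two rational fibers with two nodes each, and blow up the four nodes. They then join these two fibers to the section $e_{13}$ by symplectic resolution. In their standard basis $h,e_1,\dots,e_{17}$, the resulting $(-13)$-sphere has class
\[
s=8h-4e_1-2(e_2+\dots+e_{12})-e_{13}-2(e_{14}+\dots+e_{17}).
\]
With the components $e_{12}-e_{13},\dots,e_4-e_5$ of the second fiber, it forms the plumbing $C_{11,1}$. They show that the rational blowdown $\mathcal Y$ is an exotic $\CP\#7\CPb$.

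\begin{theorem}\label{genus2}
The deformation and the resolution above can be made holomorphically. The resulting manifold $\mathcal Y$ is diffeomorphic to a complex surface with ample canonical class, $p_g=0$ and $K^2=2$. This surface attains the bound $p\le4K^2+3$ of Theorem~\ref{main}.
\end{theorem}

\begin{proof}
The fibration comes from the pencil $y^2=x^5+\lambda$ on the Hirzebruch surface $\mathbb F_2$. Replace $x^5$ by the Chebyshev polynomial $f=x^5-5\epsilon^2x^3+5\epsilon^4x$. In the coordinates $x=1/u$, $y=1/(u^2v)$ at the base point, the pencil is spanned by $u^5v^2$ and $u-v^2(1+O(u))$. So the fiber VIII-4 and the section persist for all $\epsilon$. Since
\[
f\mp2\epsilon^5=(x\mp2\epsilon)(x^2\pm\epsilon x-\epsilon^2)^2,
\]
the fiber VIII-1 splits into two rational fibers $B_\pm$ with two nodes each.

Blow up these nodes. Let $Z$ be the union of $B_+$, $B_-$, $e_{13}$ and the nine $(-2)$-spheres. The ruling by $x$ has fiber $F=h-e_1$, and $Z$ meets a general fiber in the four points $\pm\sqrt{f\pm2\epsilon^5}$. Their cross-ratio is not constant. By Lemma~\ref{vanish}, there is no obstruction to extending local deformations of the nodes of $Z$ to a deformation of the pair.

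Smooth the two nodes $B_\pm\cap e_{13}$ and keep the others. This gives a complex surface in which $s$ and the whole chain are holomorphic. The ruling and the exceptional curve $e_{13}$ survive a small deformation, and the cross-ratio stays non-constant. Here $D=s$, $d_\ell=10/11$ and $H^2=2$. Also
\[
2K+s=2F+e_{13},\qquad H\cdot e_{13}=-1+\tfrac{10}{11}+\tfrac9{11}>0.
\]
Lemmas~\ref{smooth} and~\ref{ball} complete the proof.
\end{proof}

\subsection{Arbitrary rational blowdowns of rational surfaces}\label{arbitrary}
A \emph{presentation} of a smooth $4$-manifold $Y$ is a rational symplectic $4$-manifold $X$ together with disjoint symplectic chains $C_{p_\nu,q_\nu}$ whose rational blowdown is diffeomorphic to $Y$. We put no condition on the symplectic class.

\begin{theorem}\label{all}
Let $Y$ be a smooth $4$-manifold with $\kappa=2e(Y)+3\sigma(Y)>0$ that is not diffeomorphic to a rational surface and contains no embedded $(-1)$-sphere. If $Y$ has a presentation, then it has one in which every chain has length at most $6\kappa+2$. For an exotic $\CP\#k\CPb$ this number is $56-6k$.
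\end{theorem}

\begin{proof}
Choose a presentation that minimizes $\sum(p_\nu-1)$. Let $J$ make all the chains holomorphic and be generic elsewhere, and let $H=K_Y\in H^2(X;\R)$. Since $b_2^+=1$ and $H^2>0$, Theorem~\ref{SW}(b) for $Y$ gives $H\cdot[\omega_X]>0$.

We first show that $H$ is nef, using flips as in \cite{HTU,EU}. Suppose $H\cdot E<0$ for a curve $E$. The projection $E'$ of $E$ to $H^2(Y;\R)$ has positive area and $H\cdot E'<0$. By the light cone lemma, $E^2\le E'^2<0$. So $E$ is exceptional, and its union $Z$ with the chains it meets is negative definite.

After a small isotopy the intersections in $Z$ are orthogonal. A neighborhood $V$ of $Z$ is then determined by the graph and the areas \cite{GS}. So we may identify $V$ with a K\"ahler neighborhood of the exceptional set in a resolution of a normal surface singularity $\overline V$. Let $V'$ be obtained from $V$ by contracting the chains. Then $-K_{V'}$ is ample over $\overline V$, so $\overline V$ is a rational singularity. As $H^2(V',T_{V'})=0$, the local smoothings $\{xy=z^p+s\}/\mu_p$ extend to a smoothing $\mathcal V'$ of $V'$, and this blows down to a deformation of $\overline V$.

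If that contraction is divisorial, then the general fiber of $\mathcal V'$ contains a $(-1)$-curve, and so $Y$ contains a $(-1)$-sphere. Hence it is small, and it has a flip $\mathcal V^+$, whose central fiber is a partial resolution of $\overline V$ with only Wahl singularities \cite{KM,HTU}. Let $V^+$ be the minimal resolution of this fiber. The two families agree away from the flipped curves. So the rational blowdowns of $V$ and $V^+$ are diffeomorphic relative to the boundary.

Replace $V$ by $V^+$ in $X$. On $V\setminus Z$ the K\"ahler form has a potential with logarithmic poles along $Z$. Its regularized maximum with a small multiple of such a potential for $V^+$, shifted by a constant, gives a symplectic form on the new manifold. This manifold has a common blowup with $X$, so it is rational, and we have a new presentation of $Y$.

The number of exceptional divisors of discrepancy less than $1$ drops under a flip \cite[Chapter 6]{KM2}. Each Wahl point of index $p$ contributes exactly $p-1$ such divisors to $\mathcal V'$, and at least $p-1$ to $\mathcal V^+$. So $\sum(p_\nu-1)$ has decreased, a contradiction. Thus $H$ is nef.

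By Theorem~\ref{SW}(c) and Theorem~\ref{inflation}, the chains stay symplectic for forms in the classes $[\omega_X]+sH$, $s\ge0$. Fix one chain, and rationally blow down all the others for such a form. Call the result $X'$, and choose $J$ on $X'$ as in Subsection~\ref{curves}. By \eqref{classes}, every curve $\Gamma\subset X'$ outside the remaining chain satisfies
\begin{equation}\label{positive}
([\omega_Y]+sH)\cdot\Gamma>0.
\end{equation}

Suppose $H\cdot\Gamma<0$. The projection $v$ of $\Gamma$ to $H^2(Y;\R)$ lies in a lattice independent of $s$, and $v^2\ge\Gamma^2\ge-1$. Moreover $v$ is orthogonal to some point of the segment from $[\omega_Y]$ to $H$, which is a compact subset of the positive cone. Only finitely many lattice vectors have these properties. For large $s$, all of them with $H\cdot v<0$ violate \eqref{positive}. So $H$ is nef on $X'$, and $(*)$ holds. Proposition~\ref{key} bounds the length of the chosen chain.
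\end{proof}

\begin{remark}
When $b_2^+=1$ we have $K^2\le9$, so Theorems~\ref{main} and~\ref{all} give the absolute bound $\ell\le56$. We do not know whether $6K^2+2$ is attained for $5\le K^2\le9$, and our bound on the index is not claimed to be optimal. Corollary~\ref{stable} does not cover the non-normal points of a degeneration. Theorem~\ref{all} leaves only finitely many plumbings to consider in the search for a minimal exotic $\CP\#k\CPb$, but it does not decide which $k$ can be reached.
\end{remark}

\end{document}
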